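\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\Ds}{\Delta_{\mathrm{sos}}}
\newcommand{\Db}{\Delta_{\mathrm{box}}}
\newcommand{\tn}[1]{[\![#1]\!]}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\re}{Re}

\title{\bfseries The Phase Transition of the Sum-of-Squares Hierarchy\\ in Binary Compressed Sensing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Basis pursuit with box constraints recovers a binary signal of length $N$ from about $N/2$ Gaussian measurements, and from fewer if the signal is sparse. It uses only the convex hull of the alphabet. We determine how much can be gained by keeping the alphabet itself and relaxing through the sum-of-squares hierarchy.

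For every signal density we give a sharp threshold in the form of a scalar variational formula. Above the threshold a fixed level of the hierarchy recovers the signal exactly. Below it all levels up to $(\log N)^{1/4}$ fail, hence all levels of polynomial size. The threshold lies strictly below that of basis pursuit, but for balanced signals it exceeds $0.498N$. We also show that a fixed level recovers all $2^N$ binary signals simultaneously from $(1-c)N$ measurements, whereas basis pursuit needs $N$. The failure result rests on a deterministic theorem that extends incoherent covariance matrices to high-order pseudo-moments.
\end{abstract}

\noindent\textbf{Keywords.} Compressed Sensing, Binary Signals, Sum of Squares, Null Space Property, Phase Transitions\\
\textbf{AMS classification.} 15B52, 60B20, 90C22, 94A12

\section{Introduction}

Signals in digital communications are often known to be binary. This prior is far more restrictive than sparsity, but it is not convex, and a convex decoder has to discard some of it. This paper studies how much of the prior a convex relaxation of polynomial size can exploit.

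\subsection{Binary Signals and Box Constraints}

Let $K\subset[N]$ have $k$ elements, let $A\in\R^{m\times N}$ have independent standard normal entries, and let $b=A\one_K$. Throughout, $m/N\to\alpha\in(0,1)$ and $k/N\to\rho\in(0,1)$. The phrase ``with high probability'' means with probability tending to one.

Keiper, Kutyniok, Lee and Pfander \cite{KKLP}, following Stojnic \cite{Sto}, analyze the program
\begin{equation}\label{Pbin}
\min\|x\|_1\quad\text{subject to}\quad Ax=b,\quad x\in[0,1]^N.\tag{$P_{\rm bin}$}
\end{equation}
Let $g$ be standard normal and let $s$ be an independent sign with $\mathbb P(s=-1)=\rho$. The phase transition of \eqref{Pbin}, or of its mirrored version if $\rho>1/2$, occurs at
\begin{equation}\label{eq:box}
\alpha=\Db(\rho):=\min_{\tau\in\R}\E(g-\tau s)_+^2\le\tfrac12 .
\end{equation}
The box enters \eqref{Pbin} as a tractable substitute for $\{0,1\}^N$. It is therefore natural to ask whether \eqref{eq:box} reflects this particular substitute or a limit of convex relaxation.

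\subsection{Recovery using Sums of Squares}

The standard way to tighten a relaxation is the hierarchy of Lasserre and Parrilo \cite{Las,Par}. Its level $D\ge1$ asks for a linear functional $L$ on the polynomials in $x$ of degree at most $2D$ such that
\begin{equation}\label{PD}
\begin{gathered}
L(1)=1,\qquad L(f^2)\ge0,\qquad L\big((x_i^2-x_i)f\big)=0,\\
L\big((Ax-b)_jf\big)=0,\qquad L\big((\textstyle\sum_ix_i-k)f\big)=0
\end{gathered}\tag{$P_D$}
\end{equation}
for all $i,j$ and all polynomials $f$ for which the argument has degree at most $2D$. This is a semidefinite program of size $N^{O(D)}$, and evaluation at $\one_K$ is a solution. We say that \eqref{PD} \emph{recovers} $\one_K$ if every solution satisfies $L(x)=\one_K$.

We give the program the value of $k$. A spurious solution of \eqref{PD} is then also spurious for the variants that minimize $L(\sum_ix_i)$ or allow a tolerance in the measurements.

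\subsection{Previous Work}

The transition at $N/2$ for box constraints appears in \cite{DT,MR,Sto}. The paper \cite{KKLP} treats general alphabets through the statistical dimension \cite{ALMT}. It also shows that box constraints bring no gain over positivity constraints for uniform recovery. Celentano and Montanari \cite{CM} proved limits for symmetric convex penalties. These do not cover \eqref{PD}, which imposes the measurements on higher moments as well. Semidefinite methods for binary compressed sensing are proposed in \cite{FA,AGA}. We know of no earlier sharp threshold for them when $m$ and $k$ are proportional to $N$.

The closest lower bounds concern the homogeneous problem of finding a sign vector in a subspace. Grigoriev \cite{Gri} treated a single equation. Ghosh, Jeronimo, Jones, Potechin and Rajendran \cite{GJJPR} treated random subspaces up to polynomial degree. Mohanty, Raghavendra and Xu \cite{MRX} lifted pseudo-moments from degree two to degree four. Kunisky \cite{Kun} gave deterministic extensions, based on multiharmonic polynomials, to high degree for covariances of nearly full rank and to degree six for covariances of low rank. We use the same harmonic spaces. In our problem the pseudo-moments have a nonzero mean that depends on $A$, and the resulting unequal variances determine the threshold.

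Two nonconvex methods serve for comparison. Lattice reduction needs very few measurements if they have extremely high precision \cite{GZ}. Approximate message passing recovers all but an arbitrarily small fraction of a balanced signal once $\alpha$ exceeds a constant close to $0.48$ \cite{BM,JGMS}.

\subsection{Our Contribution}

\begin{itemize}
\item \emph{Phase Transition.} We determine the exact threshold $\Ds(\rho)$ of the hierarchy for every density $\rho$ (Theorem \ref{thm:main}).
\item \emph{Comparison of Decoders.} The hierarchy strictly improves on \eqref{Pbin} at every density (Proposition \ref{prop:strict}). For $\rho=1/2$ it saves fewer than $0.002N$ measurements and does not reach message passing (Section \ref{sec:num}).
\item \emph{Uniform Recovery.} A null space property for the hierarchy (Theorem \ref{thm:nsp}) yields simultaneous recovery of all binary signals from $(1-c)N$ measurements (Theorem \ref{thm:unif}).
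\item \emph{Pseudo-Moments.} We prove a deterministic extension theorem for biased binary variables that allows covariances of proportionally deficient rank (Theorem \ref{thm:ext}).
\end{itemize}

The letters $c,C$ denote positive constants independent of $N$. The symbol $\circ$ is the entrywise product. Unless stated otherwise, $\|\cdot\|$ is the Euclidean norm of a vector, the operator norm of a matrix, or the $L^2$ norm of a random variable.

\section{Phase Transition of the Hierarchy}

A random variable $F\in[0,1]$, defined jointly with $(s,g)$, is \emph{admissible} if $\E[sF]=0$ and $\E[F(1-F)]>0$. Put
\[
\cG(F)=\frac{(\E[gF])_+^2}{\E F^2},\qquad
\cS(F)=\frac{\big(\E\sqrt{F(1-F)}\big)^2}{\E[F(1-F)]},\qquad
\Ds(\rho)=\sup_{F\text{ admissible}}\min\{\cG(F),\cS(F)\}.
\]

\begin{theorem}\label{thm:main}
Let $A$ be Gaussian, let $K$ be independent of $A$, and let $m/N\to\alpha$, $k/N\to\rho$.
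\begin{enumerate}
\item[(i)] If $\alpha>\Ds(\rho)$, there is a constant $D=D(\alpha,\rho)$ such that \eqref{PD} recovers $\one_K$ with high probability.
\item[(ii)] If $\alpha<\Ds(\rho)$, there is $\theta>0$ such that, with high probability, \eqref{PD} has for every $D\le(\log N)^{1/4}$ a solution with $\theta\le L(x_i)\le1-\theta$ for all $i$.
\end{enumerate}
\end{theorem}

The variable $F$ models the entries of $|L(x)-\one_K|$. The condition $\cG(F)\ge\alpha$ comes from the requirement that $L(x)-\one_K$ lie in $\ker A$, and this is all that \eqref{Pbin} sees. The condition $\cS(F)\ge\alpha$ is new. A binary variable of mean $F$ has variance $F(1-F)$, and a covariance of high rank on $\ker A$ cannot have a very uneven diagonal. The theorem says that the hierarchy detects no further obstruction.

We record two properties of the threshold before turning to the proof.

\begin{proposition}\label{prop:strict}
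The function $\Ds$ is continuous on $(0,1)$, and $\Ds(\rho)<\Db(\rho)$ for every $\rho$.
\end{proposition}

\begin{proof}
Let $\rho'$ be close to $\rho$. There is an event of probability $1-O(|\rho-\rho'|)$ conditionally on which $(s,g)$ has the law belonging to $\rho'$. Use a variable admissible for $\rho'$ on this event and $0$ elsewhere. This multiplies $\cG$ and $\cS$ by the probability of the event. Continuity follows.

Let $\tau$ attain \eqref{eq:box} and put $f=(g-\tau s)_+$, so that $\E[sf]=0$. Every admissible $F$ satisfies
\begin{equation}\label{eq:Gbox}
\E[gF]=\E[(g-\tau s)F]\le\E[fF]\le\|f\|\|F\|,\qquad\text{hence}\quad\cG(F)\le\Db(\rho).
\end{equation}
Suppose that $\cG(F_n)\to\Db(\rho)$. Then $F_n/\|F_n\|-f/\|f\|\to0$ in $L^2$. Since $f$ is unbounded and $F_n\le1$, we have $\|F_n\|\to0$. Thus $F_n(1-F_n)/\|F_n\|-f/\|f\|\to0$ in $L^1$, and
\[
\cS(F_n)\to\frac{(\E\sqrt f)^2}{\E f}<\mathbb P(f>0)=\E[gf]=\E f^2=\Db(\rho).
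\]
Here we used the strict Cauchy--Schwarz inequality and Gaussian integration by parts.
\end{proof}

For the proof of Theorem \ref{thm:main} we move the signal to the origin. Let $s_i=-1$ on $K$ and $s_i=1$ elsewhere, and substitute $x_i=(\one_K)_i+s_iu_i$. The matrix $A\diag(s_i)$ is again Gaussian, and we rename it $A$. Then \eqref{PD} becomes the level $D$ relaxation of
\begin{equation}\label{eq:hom}
u\in W,\qquad u_i^2=u_i\quad(i\in[N]),
\end{equation}
where $W=\ker\hat A$ and $\hat A$ is $A$ with the row $(s_1,\dots,s_N)$ appended. Recovery means that every solution has mean $L(u)=0$.

\section{Recovery above the Transition}

\subsection{A Null Space Property for the Hierarchy}

\begin{definition}
A subspace $W\subset\R^N$ has the \emph{covariance NSP} with constants $\eta\in(0,1)$ and $C_0$ if every nonzero $\mu\in W\cap[0,1]^N$ satisfies the following.
\begin{enumerate}
\item[(a)] $\|\mu\|\le C_0\|\mu\|_1/\sqrt N$ and $\|\mu\|_1\le C_0\sum_i\mu_i(1-\mu_i)$.
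\item[(b)] Every matrix $\Sigma\succeq0$ with range in $W$ and with diagonal $\mu$ or $\mu-\mu\circ\mu$ has $\|\Sigma\|\ge\eta\tr\Sigma$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:nsp}
If $W$ has the covariance NSP, there is $D=D(\eta,C_0)$ such that every level $D$ solution of \eqref{eq:hom} has mean zero.
\end{theorem}

\begin{proof}
We begin with the conditioning method of \cite{BRS,RT}. Let $L$ be a solution of level at least two, with mean $\mu$ and covariance $\Sigma=L(uu^T)-\mu\mu^T$. Then $\mu\in W\cap[0,1]^N$, and $\Sigma\succeq0$ has range in $W$ and diagonal $\mu-\mu\circ\mu$.

If $0<\mu_i<1$, the functionals $L(u_i\,\cdot)/\mu_i$ and $L((1-u_i)\,\cdot)/(1-\mu_i)$ are solutions one level lower. Their average with weights $\mu_i$ and $1-\mu_i$ is $L$. The same average of their covariance traces is $\tr\Sigma-\sum_l\Sigma_{il}^2/\Sigma_{ii}$. If $\Sigma\neq0$, some $i$ therefore lowers the trace by at least $\|\Sigma\|_F^2/\tr\Sigma\ge\eta^2\tr\Sigma$, by (b). Condition $j$ times and apply (a) to the resulting means. We obtain
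\begin{equation}\label{eq:small}
\|L(u)\|_1\le\delta_jN,\qquad\delta_j:=C_0(1-\eta^2)^j,
\end{equation}
for every solution of level $j+1$.

Now let $L$ have level $j+2$ and mean $\mu\ne0$. The matrix $U=L(uu^T)$ has diagonal $\mu$. If $\mu_i=0$, its $i$-th row vanishes. Otherwise $U_{il}=\mu_i\nu^i_l$, where $\nu^i\in[0,1]^N$ is the mean of $L(u_i\,\cdot)/\mu_i$. By symmetry $0\le U_{il}\le\mu_l$. Hence \eqref{eq:small} and (a) give
\[
\|U\|_F^2\le\sum_{i:\mu_i>0}\mu_i\langle\nu^i,\mu\rangle\le\|\mu\|_1\sqrt{\delta_jN}\,\|\mu\|\le C_0\sqrt{\delta_j}\,(\tr U)^2 .
\]
This contradicts (b) as soon as $C_0\sqrt{\delta_j}<\eta^2$.
\end{proof}

\subsection{Gaussian Matrices}

We use Gordon's inequality \cite[Thm.~9.21]{FR}. If $T$ is a set of unit vectors and $\ell(T)=\E\sup_{w\in T}\langle\mathbf g,w\rangle$ for a standard normal vector $\mathbf g$, then
\begin{equation}\label{eq:gordon}
\mathbb P\Big(\inf_{w\in T}\|Aw\|\le\frac m{\sqrt{m+1}}-\ell(T)-t\Big)\le e^{-t^2/2}.
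\end{equation}
In this subsection and the next, let $\mathbb P(s=-1)=k/N$. For $w\in\R^N$, let $F_w$ be the function of $(s,g)$ that is nondecreasing in $g$ and for which $(s,F_w)$ has the empirical law of the pairs $(s_i,w_i)$.

\begin{lemma}\label{lem:kernel}
For $0<\delta<\alpha$ there is $\eta>0$ such that the following hold with high probability.
\begin{enumerate}
\item[(i)] Every $w\in\ker A$ satisfies $\E[gF_w]\ge\sqrt{\alpha-\delta}\,\|F_w\|$.
\item[(ii)] If $\Sigma\succeq0$ has range in $\ker A$ and $(\sum_i\sqrt{\Sigma_{ii}})^2\le(\alpha-\delta)N\tr\Sigma$, then $\|\Sigma\|\ge\eta\tr\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $T$ be the set of unit vectors that violate the inequality. For $w\in T$ we have $\|F_w\|=N^{-1/2}$, and the rearrangement inequality gives
\[
\langle\mathbf g,w\rangle\le N\,\E[F_{\mathbf g}F_w]\le\sqrt N\big(\sqrt{\alpha-\delta}+\|F_{\mathbf g}-g\|\big).
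\]
The last norm tends to zero in mean, since empirical Gaussian measures converge in the quadratic Wasserstein distance. Now apply \eqref{eq:gordon}.

(ii) Put $\delta'=\delta/3$. Consider all vectors $\tau$ whose entries are positive integer multiples of $\delta'$ with sum at most $(\alpha-\delta')N$. There are at most $2^{N/\delta'}$ of them. Let $T_\tau$ be the set of unit vectors with $\sum_iw_i^2/\tau_i\le1$. By Cauchy--Schwarz, $\ell(T_\tau)^2\le\sum_i\tau_i$. So by \eqref{eq:gordon}, the matrices $A'$ with $\|A'w\|\ge c\sqrt N$ on $T_\tau$ form a set of Gaussian measure at least $1/2$.

Suppose $\ker A$ contains $j$ orthonormal vectors from $T_\tau$. Then $A$ has Frobenius distance at least $c\sqrt{jN}$ from this set. By Gaussian isoperimetry, this has probability at most $e^{-c^2jN/2}$. Fix $j$ so large that a union bound over $\tau$ applies. Then, for every $\tau$, the form $\sum_iw_i^2/\tau_i-\|w\|^2$ has fewer than $j$ nonpositive eigenvalues on $\ker A$. Each is at least $-1$. Therefore
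\[
\sum_i\Sigma_{ii}/\tau_i\ge\tr\Sigma-j\|\Sigma\| .
\]
Given $\Sigma\ne0$, let $\tau_i$ be the least positive multiple of $\delta'$ that is at least $(\alpha-2\delta')N\sqrt{\Sigma_{ii}}/\sum_l\sqrt{\Sigma_{ll}}$. The left side is then at most $\frac{\alpha-3\delta'}{\alpha-2\delta'}\tr\Sigma\le(1-\delta')\tr\Sigma$. We can take $\eta=\delta'/j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
By continuity, choose $\delta$ with $\Ds(k/N)<\alpha-\delta$ for large $N$. We verify the covariance NSP. Let $\mu\in W\cap[0,1]^N$ be nonzero and put $F=F_\mu$.

For $0<t<1$ the variable $tF$ is admissible, and $\cG(tF)\ge\alpha-\delta$ by Lemma \ref{lem:kernel}(i). Hence $\cS(tF)<\alpha-\delta$. The limits $t\to0$ and $t\to1$ give the hypothesis of Lemma \ref{lem:kernel}(ii) for the diagonals $\mu$ and $\mu-\mu\circ\mu$. This proves (b).

Next, $\sqrt{\alpha-\delta}\,\|F\|\le\E[|g|F]\le t\,\E F+\|g1_{|g|>t}\|\|F\|$. A large constant $t$ gives the first part of (a).

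For the second part, the small ball bound for $\chi^2_m$ gives $\mathbb P(\|Ay\|\le c\sqrt N\|y\|)\le4^{-N}$ for fixed $y\ne0$ and small $c$. So with high probability $\|Ay\|\ge c\sqrt N\|y\|$ for all $y\in\{0,\pm1\}^N$, and also $\|A\|\le3\sqrt N$. Round $\mu$ to $y\in\{0,1\}^N$ and put $V=\sum_i\mu_i(1-\mu_i)$. Since $A\mu=0$, we get $c\|y\|\le3\|y-\mu\|\le3\sqrt V$. Thus $\|\mu\|_1\le\|y\|^2+2V\le CV$. Theorem \ref{thm:nsp} completes the proof.
\end{proof}

\subsection{Uniform Recovery}

Whenever $m<N$, the program \eqref{Pbin} fails on some signal: take a nonzero $w\in\ker A$ with $\sum_iw_i\le0$ and let $K=\{i:w_i<0\}$. The hierarchy behaves differently.

\begin{theorem}\label{thm:unif}
There are constants $\alpha<1$ and $D$ such that, for Gaussian $A$ with $m\ge\alpha N$ rows, \eqref{PD} recovers all signals in $\{0,1\}^N$ simultaneously with high probability.
\end{theorem}

\begin{proof}
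Let $\alpha_0$ be the supremum of $\min\{(\E[|g|F])^2/\E F^2,\ \cS(F)\}$ over all $F\in[0,1]$ with $\E[F(1-F)]>0$. If the first ratio tends to $1$, the argument of Proposition \ref{prop:strict} gives $\cS(F)\to(\E\sqrt{|g|})^2/\E|g|<1$. Hence $\alpha_0<1$. Choose $\alpha_0<\alpha-\delta<\alpha<1$ and keep only $\lceil\alpha N\rceil$ rows.

It suffices to prove the covariance NSP for all subspaces $S\ker A$, where $S$ is a diagonal sign matrix. Apply Lemma \ref{lem:kernel} once, with any fixed reference set of size $\lfloor N/2\rfloor$. For $\mu\in S\ker A\cap[0,1]^N$, the variable $F=|F_{S\mu}|$ has the empirical law of $\mu$ and satisfies $\E[|g|F]\ge\sqrt{\alpha-\delta}\,\|F\|$. Conjugation by $S$ preserves the diagonal and the norm of $\Sigma$, and the bound for $y\in\{0,\pm1\}^N$ covers all signs. The preceding proof therefore applies with $\alpha_0$ in place of $\Ds$.
\end{proof}

\section{Failure below the Transition}

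We construct a spurious solution from its first two moments. The next theorem supplies all higher moments. It is proved in Appendix \ref{app:ext}.

\begin{theorem}\label{thm:ext}
Let $N$ be sufficiently large, $d\le N$, $B=(\log N)^5$ and $1\le D\le(\log N)^{1/4}$. Let $v_1,\dots,v_N\in\R^d$ be unit vectors whose Gram matrix $\Gamma$ satisfies
\[
\|\Gamma\|\le B,\qquad\Gamma\circ\Gamma\succeq B^{-1}I,\qquad\max_i\sum_{j\ne i}\Gamma_{ij}^4\le B/N .
\]
Let $|\kappa_i|\le B$ and $q_i(w)=\langle v_i,w\rangle^2-\kappa_i\langle v_i,w\rangle-1$. Then there is a linear functional $L$ on the polynomials in $w\in\R^d$ of degree at most $2D$ with
\[
L(1)=1,\quad L(w)=0,\quad L(ww^T)=I,\quad L(f^2)\ge0,\quad L(q_ih)=0
\]
for all $i$, all $f$ of degree at most $D$ and all $h$ of degree at most $2D-2$.
\end{theorem}

For the rest of this section let $\alpha<\Ds(\rho)$. In particular, $\alpha<1/2$.

\subsection{Construction of the Mean}

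The inequality $\cG(F)>\alpha$ does not by itself produce a kernel vector whose entries have the law of $F$. The next lemma, proved in Appendix \ref{app:reg}, reduces matters to profiles that can be realized. A prime denotes the derivative in $g$.

\begin{lemma}\label{lem:reg}
There are $\theta>0$ and an admissible $F=F(s,g)\in[2\theta,1-2\theta]$, smooth and Lipschitz in $g$, such that $\cG(F)>\alpha$, $\cS(F)>\alpha$ and $\E F'^2\le\E F^2$.
\end{lemma}

Let $a_i$ and $\hat a_i$ be the columns of $A$ and $\hat A$, and put $n=m+1$. With probability $1-e^{-cN}$ the following hold.
\begin{enumerate}
\item[(E1)] $\|\hat A\|\le4\sqrt N$, and $\|\hat A_S^T\xi\|\ge c\sqrt N\|\xi\|$ for all $\xi\in\R^n$ and all column sets $S$ with $|S|\ge(1-c)N$.
\item[(E2)] Every $y\in\R^n$ equals $\hat Az$ for some $z$ with $\|z\|_\infty\le C_1\|y\|/N$.
\end{enumerate}
To see (E1), write $\xi=(\xi',\xi_n)$ and project onto the orthogonal complement of $(s_i)_{i\in S}$. The Gaussian singular value bounds \cite[Thm.~9.26]{FR} and a union bound over $S$ give $\|\hat A_S^T\xi\|\ge c\sqrt N\|\xi'\|$. Combine this with $\|\hat A_S^T\xi\|\ge\sqrt{|S|}\,|\xi_n|-3\sqrt N\|\xi'\|$. Deleting the $cN$ largest entries of $\hat A^T\xi$ then shows that $\|\hat A^T\xi\|_1\ge c'N\|\xi\|$. This is the dual form of (E2).

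\begin{lemma}\label{lem:mean}
There are random vectors $\mu,\mu^{(1)},\dots,\mu^{(N)}\in Q:=[\theta,1-\theta]^N$ with the following properties. The vector $\mu^{(i)}$ depends only on $(a_j)_{j\ne i}$ and on auxiliary randomness independent of $A$. With high probability,
\begin{equation}\label{eq:mean}
\mu\in W,\qquad\max_i\|\mu-\mu^{(i)}\|\le CN^{1/4},\qquad n\sum_j\sigma_j^2\le(1-c)\Big(\sum_j\sigma_j\Big)^2,
\end{equation}
where $\sigma_j=\sqrt{\mu_j(1-\mu_j)}$.
\end{lemma}

\begin{proof}
We first find an approximate kernel vector by message passing, in the manner of \cite{Bol,MZ}. Take $F$ from Lemma \ref{lem:reg}, and put $\alpha'=\cG(F)$ and $\tau=\E F^2/\E[gF]$. Append independent Gaussian rows to $A$ until it has $m'=\lfloor\alpha'N\rfloor$ rows, and divide by $\sqrt{m'}$. Call the result $H$. Start from $r^{-1}=0$ and $\nu^0_i=F(s_i,g_i)$ with independent standard normal $g_i$, and iterate
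\[
r^t=H\nu^t+r^{t-1},\qquad\nu_i^{t+1}=F\big(s_i,(\nu^t-H^Tr^t)_i/\tau\big).
\]
This is approximate message passing with stationary variance $\E F^2/\alpha'=\tau^2$ and Onsager coefficient $\E F'/(\alpha'\tau)=1$.

Let $\psi(q)=\E[F(s,g)F(s,\tilde g)]/\E F^2$, where $g,\tilde g$ are standard normal with correlation $q$. Put $q_0=0$ and $q_{t+1}=\psi(q_t)$. State evolution \cite{BM,BMN} gives the following limits in probability for fixed $t\ge1$. The empirical law of $(s_i,\nu_i^t)$ tends to the law of $(s,F)$, and
\[
N^{-1}\|r^t-r^{t-1}\|^2\to2(1-q_t)\E F^2 .
\]
By the Hermite expansion, $\psi$ is a power series with nonnegative coefficients. It has $\psi(0)>0$, $\psi(1)=1$ and $\psi'(1)=\E F'^2/\E F^2\le1$. So $\psi(q)>q$ on $[0,1)$, and $q_t\to1$. Recall that $H\nu^t=r^t-r^{t-1}$ and $\E[sF]=0$. Given $\delta>0$, we can thus fix $t$ such that $\nu=\nu^t$ satisfies $\|\hat A\nu\|\le\delta N$ with high probability.

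For small $\delta$, (E2) gives a point $\mu^\circ\in W$ with $\|\mu^\circ-\nu\|_\infty\le C_1\delta\le\theta/4$. Let $\mu$ be the Euclidean projection of $\nu$ onto $W\cap Q$, with $\mu=\nu$ if this set is empty. Then $\|\mu-\nu\|\le C_1\delta\sqrt N$. Since $\cS(F)>\alpha$, the last part of \eqref{eq:mean} holds if $\delta$ is small enough.

Define $\nu^{(i)}$, $W^{(i)}$ and $\mu^{(i)}$ in the same way after replacing $a_i$ by an independent copy. With high probability (E1) and (E2) hold for all these matrices, and all versions of $H$ have bounded norm. The function $F$ is Lipschitz, and the $i$-th coordinate of an iterate changes by at most $1$. Induction on $t$ therefore gives $\|\nu-\nu^{(i)}\|\le C$.

Let $x\in W^{(i)}\cap Q$. Then $\|\hat Ax\|\le C\sqrt N$, so by (E2) some point of $W$ lies within $C/\sqrt N$ of $x$ in every coordinate. Mixing it with $\mu^\circ$, with weight $C'/\sqrt N$ on $\mu^\circ$, gives a point of $W\cap Q$ at bounded Euclidean distance from $x$. The same argument applies with $W$ and $W^{(i)}$ exchanged. So the two convex sets have Hausdorff distance $h\le C$.

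Let $\mu'$ be the projection of $\nu$ onto $W^{(i)}\cap Q$. The projection inequalities give
\[
\langle\nu-\mu,\mu'-\mu\rangle\le h\|\nu-\mu\|,\qquad\langle\nu-\mu',\mu-\mu'\rangle\le h\|\nu-\mu'\|.
\]
Adding them yields $\|\mu-\mu'\|^2\le2h\sqrt N$. Finally, $\|\mu'-\mu^{(i)}\|\le\|\nu-\nu^{(i)}\|\le C$.
\end{proof}

\subsection{Construction of the Covariance}

\begin{lemma}\label{lem:cov}
With high probability there is a real matrix $\Sigma\succeq0$ with range $W$ and diagonal $(\sigma_i^2)_i$ such that
\[
\|\Sigma\|\le C,\qquad\Sigma\circ\Sigma\succeq cI,\qquad\max_i\sum_{j\ne i}\Sigma_{ij}^4\le C(\log N)^4/N .
\]
\end{lemma}

\begin{proof}
We use the real part of a complex resolvent. For a large constant $T$ put
\[
z_j=\sigma_j^2+\mathrm iT\sigma_j,\qquad\gamma=n\Big/\sum_jz_j,\qquad\lambda_j=1/z_j-\gamma .
\]
Then $\re(1/z_j)\ge1/(T^2+1)$, while $0<\re\gamma\le(1-c)/T^2$ by \eqref{eq:mean}. Thus $\re\lambda_j\ge c'$ and $|\lambda_j|\le C$.

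Let $\Omega=\diag(1/\lambda_j)$ and $G=(\hat A\Omega\hat A^T)^{-1}$. Let the columns of $V$ be an orthonormal basis of $W$, and put $P=VV^T$. Define
\[
R=V(V^T\Omega^{-1}V)^{-1}V^T=\Omega-\Omega\hat A^TG\hat A\Omega .
\]
For an invertible complex symmetric matrix $M$ we have $\re(M^{-1})=M^{-1}(\re M)(M^{-1})^*$. Hence $cP\preceq\re R\preceq CP$ and $\re G\succeq0$.

Define $G_i$ like $G$ with column $i$ omitted, and put $\gamma_i=\hat a_i^TG_i\hat a_i$. Then $\re\gamma_i\ge0$, and $\|G\|,\|G_i\|\le C/N$ by (E1). The Sherman--Morrison formula gives
\begin{equation}\label{eq:SM}
R_{ii}=\frac1{\lambda_i+\gamma_i},\qquad R_{ij}=-\frac{R_{ii}}{\lambda_j}\,\hat a_i^TG_i\hat a_j\quad(j\ne i).
\end{equation}

\emph{Off-diagonal entries.} Put $\varepsilon=N^{-1/4}\log N$. Define $\Omega^\circ$ and $G_i^\circ$ like $\Omega$ and $G_i$, using $\mu^{(i)}$ in place of $\mu$. By \eqref{eq:mean} they obey the same bounds, and $\|\Omega-\Omega^\circ\|_F\le CN^{1/4}$. They do not depend on $a_i$. Concentration of Gaussian linear and quadratic forms therefore gives, with high probability and for all $i\neq j$,
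\[
|\hat a_i^TG_i^\circ\hat a_j|+|\hat a_i^TG_i^\circ\hat a_i-\tr G_i^\circ|\le CN^{-1/2}\log N .
\]
The resolvent identity reads
\[
\hat a_i^T(G_i^\circ-G_i)\hat A=\sum_{l\ne i}(\hat a_i^TG_i^\circ\hat a_l)(\Omega-\Omega^\circ)_{ll}\,\hat a_l^TG_i\hat A .
\]
Since $\|\hat A^TG_i\hat A\|\le C$, this row vector has Euclidean norm $O(\varepsilon)$. By \eqref{eq:SM} we conclude that $\sum_{j\ne i}|R_{ij}|^4\le C\varepsilon^4$. The resolvent identity also gives
\[
|\tr G-\tr G_i^\circ|\le\frac CN\Big(1+\sum_l|(\Omega-\Omega^\circ)_{ll}|\Big)=O(\varepsilon).
\]
So $\gamma_i=\hat\gamma+O(\varepsilon)$ for all $i$, where $\hat\gamma=\tr G$.

\emph{Diagonal entries.} From $\tr(\Omega^{-1}R)=N-n$ we get $\sum_i\gamma_i/(\lambda_i+\gamma_i)=n$. Put $\hat z_i=1/(\lambda_i+\hat\gamma)$. Then $c\le|\hat\gamma|\le C$ and
\[
\frac1{\hat\gamma}=\frac1n\sum_i\hat z_i+O(\varepsilon),\qquad\frac1\gamma=\frac1n\sum_iz_i .
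\]
Take real parts and use $\re\hat z_i\ge(c'+\re\hat\gamma)|\hat z_i|^2$. This gives $|\hat\gamma|^2n^{-1}\sum_i|\hat z_i|^2\le1-c$, and the same bound holds without hats. Subtracting the two equations gives
\[
(\gamma-\hat\gamma)\Big(1-\frac{\gamma\hat\gamma}n\sum_iz_i\hat z_i\Big)=O(\varepsilon).
\]
By Cauchy--Schwarz the second factor has modulus at least $c$. Hence $\hat\gamma=\gamma+O(\varepsilon)$ and $\re R_{ii}=\sigma_i^2+O(\varepsilon)$.

\emph{Exact diagonal.} Formula \eqref{eq:SM} and the concentration of $\gamma_i$ also hold for $\Omega=I$, in which case $R=P$. So all $P_{ii}$ equal $1-\alpha+o(1)>1/2+c$. As $\sum_{j\ne i}P_{ij}^2=P_{ii}-P_{ii}^2$, the matrix $P\circ P$ is diagonally dominant with a constant margin. Thus $P\circ P\succeq cI$, and the solution of $(P\circ P)\omega=(\sigma_i^2-\re R_{ii})_i$ has $\|\omega\|_\infty=O(\varepsilon)$.

Put $\Sigma=\re R+P\diag(\omega)P$. It has the required diagonal. The correction has operator norm $O(\varepsilon)$, so the bound on fourth powers persists and $cP\preceq\Sigma\preceq CP$. The Schur product theorem gives $\Sigma\circ\Sigma\succeq c^2P\circ P$.
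\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Let $\sigma_iv_i$ be the $i$-th row of $\Sigma^{1/2}$ and put $\kappa_i=(1-2\mu_i)/\sigma_i$. Since $\sigma_i\ge\theta$, Lemma \ref{lem:cov} verifies the hypotheses of Theorem \ref{thm:ext}. Substitute $u=\mu+\Sigma^{1/2}w$. Then $u\in W$ identically and $u_i^2-u_i=\sigma_i^2q_i(w)$. The functional of Theorem \ref{thm:ext} therefore induces a level $D$ solution of \eqref{eq:hom} with mean $\mu\in[\theta,1-\theta]^N$.
\end{proof}

\section{Numerical Values}\label{sec:num}

Let $\rho=1/2$. Let $f$ be $g$ clipped to the interval $[0.001,\,2.75]$, and take $F=f/3$. Values of the normal distribution and one quadrature give
\[
\E[gf]\approx0.49662,\quad\E f^2\approx0.49455,\quad\E[f(3-f)]\approx0.7011,\quad\E\sqrt{f(3-f)}\approx0.593 .
\]
Hence $\cG(F)\approx0.4987$ and $\cS(F)\approx0.501$. Together with Proposition \ref{prop:strict},
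\[
0.498<\Ds(1/2)<0.5 .
\]
For balanced signals, the linear program \eqref{Pbin} is thus within half a percent of every polynomial-size level of the hierarchy.

At $\alpha=0.49$ all these levels fail, although message passing finds almost all entries of the signal. Theorem \ref{thm:main} is therefore a statement about relaxations of the equations $Ax=b$, $x_i^2=x_i$, and not about all efficient algorithms. In particular, it does not concern semidefinite programs that are built to simulate message passing \cite{IS}. We have not determined the threshold of any single level, nor treated larger alphabets.

\appendix
\section{Proofs}

\subsection{Proof of Lemma \ref{lem:reg}}\label{app:reg}

Take an admissible $F$ with $\cG(F),\cS(F)>\alpha$. Monotone rearrangement given $s$ makes $F$ a function of $(s,g)$ without decreasing $\cG$ or changing $\cS$.

Let $F_0=\rho$ if $s=1$ and $F_0=1-\rho$ if $s=-1$, so that $\E[sF_0]=0$. Define the Ornstein--Uhlenbeck operator by $U_rF(s,g)=\E_{\tilde g}F(s,rg+\sqrt{1-r^2}\,\tilde g)$. Replace $F$ by $(1-\delta)U_rF+\delta F_0$ with $r$ near $1$ and $\delta$ small. We may thus assume all the claims except the last. Suppose that $\E F'^2>\E F^2$. We smooth further, and repair the loss in $\cS$ by adding more of $F_0$.

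\emph{A preliminary inequality.} Put $p=\rho(1-\rho)$ and $t=\E F/(2p)$. We claim that
\begin{equation}\label{eq:key}
\alpha(2+2t)\le1+2\sqrt p .
\end{equation}
Admissibility gives $\E[F\mid s]=tF_0$, and $\E F_0^2=p$. So $(\E[gF])^2+t^2p\le\E F^2\le2tp$, which implies $\alpha<\cG(F)\le1-t/2$. Hence $\alpha(2+2t)\le\alpha(6-4\alpha)$.

Let $x=(1-2\rho)^2$. For $\tau$ with the sign of $1-2\rho$,
\[
\E(g-\tau s)_+^2=\frac{1+\tau^2}2-\sqrt x\int_0^{|\tau|}\E|g+y|\,dy\le\frac{1+\tau^2}2-|\tau|\sqrt{2x/\pi}.
\]
With \eqref{eq:Gbox} this gives $\alpha\le1/2-x/\pi$. Since $0\le x\le1$,
\[
\alpha(6-4\alpha)\le2-\frac{2x}\pi-\frac{4x^2}{\pi^2}\le2-\frac x2-\frac{x^2}2\le1+\sqrt{1-x}=1+2\sqrt p .
\]

\emph{The new profile.} Let $a_j$ be the squared norm of the $j$-th Hermite component of $F$ in $g$. The function $r^{-2}\E(U_rF)^2=\sum_ja_jr^{2j-2}$ tends to infinity as $r\to0$. Its derivative at $1$ is $2(\E F'^2-\E F^2)>0$. So it attains its minimum at some $r\in(0,1)$. There $\tilde F=U_rF$ satisfies
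\[
\E\tilde F'^2=\E\tilde F^2,\qquad\Lambda:=r^2\E F^2-\E\tilde F^2>0 .
\]
Choose $e>0$ with $p(2et+e^2)=\Lambda$, and set $F_*=(\tilde F+eF_0)/(1+e)$. We have $\E(\tilde F+eF_0)^2=r^2\E F^2$ and $\E[g\tilde F]=r\E[gF]$. Therefore $\cG(F_*)=\cG(F)$ and $\E F_*'^2\le\E F_*^2$. It remains to show that $\cS(F_*)>\alpha$.

The functional $\Psi(V)=(\E\sqrt V)^2-\alpha\E V$ is homogeneous and superadditive on nonnegative variables, by the reverse Minkowski inequality. With $\omega=(1-\tilde F)F_0+\tilde F(1-F_0)$ we have
\[
(1+e)^2F_*(1-F_*)=U_r\big(F(1-F)\big)+\big(U_r(F^2)-\tilde F^2\big)+e\omega+e^2p .
\]
We bound $\Psi$ on the first three terms.
\begin{itemize}
\item On the first term it is at least $\Psi(F(1-F))>0$, by Jensen's inequality.
\item The second term is a variance over $\tilde g$. It is at least the squared first Hermite coefficient, which is $(1-r^2)(U_rF')^2$. So $\Psi$ is at least $(1-r^2)(\E[gF])^2-\alpha(\E F^2-\E\tilde F^2)\ge-\alpha\Lambda$.
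\item Concavity gives $\sqrt\omega\ge(1-\tilde F)\sqrt{F_0}+\tilde F\sqrt{1-F_0}$. Since $\E[s\tilde F]=0$, we get $\E\sqrt\omega\ge\E\sqrt{F_0}$ and $\E\omega=2p$. Thus $\Psi(\omega)\ge p(1+2\sqrt p-2\alpha)$.
\end{itemize}
Summing and using \eqref{eq:key} and $\alpha<1/2$, we obtain
\[
(1+e)^2\Psi\big(F_*(1-F_*)\big)>ep\big(1+2\sqrt p-\alpha(2+2t)\big)+e^2p(1-2\alpha)\ge0 .
\]
So $F_*$ has all the required properties.\hfill$\square$

\subsection{Proof of Theorem \ref{thm:ext}}\label{app:ext}

We construct the cumulants of $L$ one order at a time, so that the constraints hold exactly. We then show that cumulants of order at least three are negligible when tested on harmonic tensors. Positivity will follow by comparison with the Gaussian measure.

Put $\zeta=N^{-1/4}$. The letter $\beta$ denotes a power of $B$ with an absolute exponent, which may change from line to line. All tensors have order at most $2D$, so powers of the order are absorbed in $\beta$. For tensors, $\|\cdot\|$ is the Frobenius norm.

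For $T\in(\R^d)^{\otimes r}$, let $T[a:i]$ be the contraction of slot $a$ with $v_i$. Define $T[ab:i]$ and $T[abc:i]$ by contracting each listed slot with $v_i$. For symmetric tensors we write $T[i]$ and $T[i,j]$. The symbol $v_i^{(a)}$ means $v_i$ placed in slot $a$. We will often use
\begin{equation}\label{eq:bessel}
\sum_i\|T[a:i]\|^2\le B\|T\|^2,\qquad\Big\|\sum_iv_i\otimes Y_i\Big\|^2\le B\sum_i\|Y_i\|^2 .
\end{equation}
The same bounds hold for the systems $v_i^{\otimes2}$ and $v_i^{\otimes3}$. Also, $|\Gamma_{ij}|\le\beta\zeta$ for $i\ne j$.

Let $E=(\Gamma\circ\Gamma)^{-1}$. From $E-I=-(\Gamma\circ\Gamma-I)E$ we get, for all $l$,
\begin{equation}\label{eq:E}
\sum_i(E-I)_{li}^2\le\beta/N,\qquad\sum_i|E_{li}|\le\beta .
\end{equation}
For a family $Y=(Y_i)$ of tensors of order $r-2$, put
\[
\Ext_{ab}(Y)=\sum_{l,i}E_{li}\,v_l^{(a)}\otimes v_l^{(b)}\otimes Y_i .
\]
Then $\Ext_{ab}(Y)[ab:i]=Y_i$ and $\|\Ext_{ab}(Y)\|^2\le B\sum_i\|Y_i\|^2$. The map $\Pi_{ab}T=\Ext_{ab}((T[ab:i])_i)$ is the orthogonal projection of the slots $a,b$ onto the span of the $v_i\otimes v_i$. A tensor, not necessarily symmetric, is \emph{harmonic} if every $\Pi_{ab}$ annihilates it.

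\medskip\noindent\textbf{Step 1: Interpolation.}
Let $Y_i$ be symmetric tensors of order $r-2$. If $r\ge4$, assume that
\begin{equation}\label{eq:compat}
Y_i[j,j]=Y_j[i,i]\qquad\text{for all }i,j .
\end{equation}
Put $Z_{ab}=\Ext_{ab}(Y)$. A \emph{sweep} applies the update $T\mapsto(I-\Pi_{ab})T+Z_{ab}$ once for each pair of slots.

\begin{lemma}\label{lem:sweep}
Starting from any $T$, repeated sweeps converge to a tensor $T^\infty$ with $T^\infty[ab:i]=Y_i$ for all $a\ne b$ and all $i$. After $j\ge0$ sweeps, the distance to $T^\infty$ is at most $\beta N^{-j/5}\max_{a\ne b}\|Z_{ab}-\Pi_{ab}T\|$.
\end{lemma}

\begin{proof}
For distinct slots $a,b,c$, put $\Theta T=\sum_iv_i^{(a)}\otimes v_i^{(b)}\otimes v_i^{(c)}\otimes T[abc:i]$. Since $\sum_{j\ne i}|\Gamma_{ij}|^3\le\beta\zeta$, we have $0\preceq\Theta\preceq2I$. We claim that
\begin{equation}\label{eq:comm}
\|\Pi_{ac}R-\Theta R\|\le\beta\zeta\|R\|\qquad\text{whenever }\Pi_{ab}R=R .
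\end{equation}
Write $R=\sum_iv_i^{(a)}\otimes v_i^{(b)}\otimes X_i$, so that $\sum_i\|X_i\|^2\le B\|R\|^2$. Then
\[
R[ac:j]=v_j^{(b)}\otimes X_j[c:j]+e_j,\qquad e_j=\sum_{i\ne j}\Gamma_{ij}\,v_i^{(b)}\otimes X_i[c:j].
\]
By \eqref{eq:bessel}, $\sum_j\|e_j\|^2\le\beta\zeta^2\|R\|^2$. Projecting slot $b$ onto $v_j$ shows that $R[ac:j]$ is within $\|e_j\|$ of $v_j^{(b)}\otimes R[abc:j]$. Hence $\Pi_{ac}R$ is within $\beta\zeta\|R\|$ of
\[
\sum_{l,j}E_{lj}\,v_l^{(a)}\otimes v_l^{(c)}\otimes v_j^{(b)}\otimes R[abc:j].
\]
Replacing $E$ by $I$ gives $\Theta R$. The squared norm of the change is at most $\beta\sum_{l,j}(E-I)_{lj}^2\|R[abc:j]\|^2\le\beta\|R\|^2/N$. This proves \eqref{eq:comm}.

Consider the residuals $R_{ab}=Z_{ab}-\Pi_{ab}T$ of the current tensor $T$. They satisfy $R_{ab}[ab:i]=Y_i-T[ab:i]$. For disjoint pairs, \eqref{eq:compat} therefore gives $\Pi_{a'b'}R_{ab}=\Pi_{ab}R_{a'b'}$. For overlapping pairs, the symmetry of $Y_i$ gives $\Theta R_{ab}=\Theta R_{ac}$.

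The update for the pair $a,b$ adds $R_{ab}$ to $T$ and changes the residuals as follows.
\begin{itemize}
\item $R_{ab}$ becomes zero.
\item A disjoint residual $R_{a'b'}$ becomes $(I-\Pi_{ab})R_{a'b'}$, so its norm does not increase.
\item An overlapping residual $R_{ac}$ becomes $R_{ac}-\Pi_{ac}R_{ab}$. By \eqref{eq:comm} this is within $\beta\zeta\|R_{ab}\|$ of $(I-\Theta)R_{ac}$, and $\|I-\Theta\|\le1$.
\end{itemize}
During a sweep the largest residual norm at most doubles, and every residual is set to zero once. So a sweep multiplies the largest norm by at most $2r^2\beta\zeta\le N^{-1/5}$. Summing the increments proves the lemma.
\end{proof}

For a tensor $X\ne0$ let $n_i(X)=\sum_c\|X[c:i]\|/\|X\|$, and put $n_i(0)=0$. Then $\sum_in_i(X)^2\le\beta$. Let $X$ be harmonic of norm one, and let $a$ be a new slot. For each slot $c$ of $X$,
\[
\|\Pi_{ac}(v_i^{(a)}\otimes X)\|^2\le B\sum_j\Gamma_{ij}^2\|X[c:j]\|^2\le\beta\big(\zeta+n_i(X)\big)^2 .
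\]
Lemma \ref{lem:sweep} with $Y=0$ now shows that
\begin{equation}\label{eq:near}
v_i\otimes X\ \text{ lies within }\ \beta\big(\zeta+n_i(X)\big)\ \text{ of its harmonic projection.}
\end{equation}

\medskip\noindent\textbf{Step 2: Norms.}
A split $I|J$ of the slots turns $T$ into a matrix, whose operator norm is the supremum of $\langle T,X\otimes X'\rangle$ over unit tensors $X$ on $I$ and $X'$ on $J$. Let $\|T\|_*$ be the largest such norm over splits with $I,J\ne\emptyset$. Define $|T|_*$ in the same way with $X$ and $X'$ restricted to harmonic tensors. Put
\[
\tn T=\|T\|_*+|T|_*/\zeta .
\]
Note that $|T|_*\le\|T\|_*\le\|T\|\le\sqrt N\|T\|_*$.

Call $M$ a \emph{factor} if it is a symmetric tensor of order at least three, or the identity matrix. Put $h(M)=\tn M$ in the first case and $h(M)=1$ in the second.

\begin{lemma}\label{lem:norms}
We have $\tn{\Ext_{ab}(Y)}\le\beta H$ in each of the following cases.
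\begin{enumerate}
\item[(i)] $Y_i=T[ab:i]$ and $H=\tn T$. In other words, $\tn{\Pi_{ab}T}\le\beta\tn T$.
\item[(ii)] $Y_i=M[i]\otimes M'[i]$ for factors $M,M'$, with any arrangement of the slots, and $H=h(M)h(M')$.
\item[(iii)] $Y_i=\kappa_iM[i]$ for a factor $M$, and $H=h(M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Case (iii) is treated like (ii), with the scalar $\kappa_i$ in place of $M'[i]$. The norm of $M[i]$ is at most $h(M)$ in every split, even if one side is empty. Indeed, the contracted slot can be placed so that $M$ has slots on both sides. Fix a split with $I,J\ne\emptyset$.

\emph{Both slots on one side}, say $a,b\in I$. Then $\Ext_{ab}(Y)$ vanishes on harmonic test tensors. In case (i), $\Pi_{ab}$ does not increase the operator norm. In case (ii) we may assume that $M[i]$ has a slot in $J$. For a unit tensor $X'$ on $J$,
\[
\|\Ext_{ab}(Y)X'\|^2\le B\sum_i\|Y_iX'\|^2\le B\,h(M')^2\sum_i\|(M[i]\otimes\mathrm{Id})X'\|^2\le\beta H^2 .
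\]
The last step uses \eqref{eq:bessel} and the split of $M$ with the contracted slot on the side $I$.

\emph{Slots on opposite sides}, say $a\in I$ and $b\in J$. Then
\begin{equation}\label{eq:straddle}
\langle\Ext_{ab}(Y),X\otimes X'\rangle=\sum_{l,i}E_{li}\,\langle Y_i,X[a:l]\otimes X'[b:l]\rangle .
\end{equation}
Each $Y_i$ has norm at most $\beta H$ in the induced split. By \eqref{eq:E} and \eqref{eq:bessel}, the sum is at most $\beta H$ for unit $X,X'$.

For unit harmonic tensors $S,S'$ on $I\setminus\{a\}$ and $J\setminus\{b\}$, we claim that
\begin{equation}\label{eq:slice}
|\langle Y_i,S\otimes S'\rangle|\le\beta H\big(\zeta+n_i(S)+n_i(S')\big).
\end{equation}
In case (i), the inner product is $\langle T,(v_i\otimes S)\otimes(v_i\otimes S')\rangle$. Replace both test tensors by their harmonic projections, and use \eqref{eq:near} and $|T|_*\le\zeta H$.

In case (ii), if $M$ is the identity, then $M[i]=v_i$ is contracted with $S$ or $S'$, and \eqref{eq:slice} follows at once. Otherwise restore the contracted slot of $M$ so that $M$ has slots on both sides. This replaces one test tensor, say $S$, by $v_i\otimes S$. Pass to its harmonic projection, at the cost given by \eqref{eq:near}. A harmonic tensor is harmonic in every subset of its slots, and operator norms multiply under tensor products. So the remaining term is at most $|M|_*h(M')\le\zeta H$. This proves \eqref{eq:slice}.

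Now let $X,X'$ in \eqref{eq:straddle} be harmonic. Then $X[a:l]$ and $X'[b:l]$ are harmonic, and $n_l$ vanishes on both. By \eqref{eq:E} and Cauchy--Schwarz, $\sum_i|E_{li}|\,n_i(X[a:l])\le\beta\zeta$, and likewise for $X'$. Hence \eqref{eq:straddle} is at most $\beta H\zeta\sum_l\|X[a:l]\|\|X'[b:l]\|\le\beta H\zeta$.
\end{proof}

\medskip\noindent\textbf{Step 3: The cumulants.}
Let $M_2$ be the identity matrix. We construct symmetric tensors $M_3,\dots,M_{2D}$ and write $\Phi_r(t)=\sum_{p=2}^r\langle M_p,t^{\otimes p}\rangle/p!$. They will have three properties for $r\geq3$:
\begin{enumerate}
\item[(C1)] for every $i$, the series $q_i(\partial)e^{\Phi_r}$ has no terms of degree at most $r-2$;
\item[(C2)] $M_r$ is orthogonal to all harmonic tensors;
\item[(C3)] $h(M_r)\le\beta_0^{r^3}$, where $\beta_0$ is one fixed power of $B$.
\end{enumerate}
With $\partial_i$ the derivative along $v_i$, we have
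\[
e^{-\Phi}q_i(\partial)e^\Phi=\partial_i^2\Phi+(\partial_i\Phi)^2-\kappa_i\partial_i\Phi-1 .
\]
So (C1) holds for $r=2$. Assume that the tensors of order below $r$ have been constructed. By the Leibniz rule, the series $q_i(\partial)e^{\Phi_{r-1}}$ starts with $-\langle Y_i,t^{\otimes(r-2)}\rangle/(r-2)!$, where
\[
Y_i=\kappa_iM_{r-1}[i]-\sum_SM_{|S|+1}[i]\otimes M_{r-1-|S|}[i].
\]
The sum runs over the nonempty proper subsets $S$ of the $r-2$ slots, and the first factor occupies $S$. Property (C1) for $r$ is equivalent to $M_r[i,i]=Y_i$ for all $i$.

The operators $q_i(\partial)$ and $q_j(\partial)$ commute. Comparing the terms of degree $r-4$ in $q_j(\partial)q_i(\partial)e^{\Phi_{r-1}}$ gives \eqref{eq:compat}. Apply Lemma \ref{lem:sweep} with $T=0$, and let $M_r$ be the symmetrization of $T^\infty$. Then (C1) holds. Every increment lies in the range of some $\Pi_{ab}$, which gives (C2).

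Let $H$ be the maximum of $h(M_{r-1})$ and the products $h(M_p)h(M_{r-p})$ for $2\le p\le r-2$. By Lemma \ref{lem:norms}, $\tn{Z_{ab}}\le\beta2^rH$, and the tensor $T$ obtained after four sweeps has $\tn T\le\beta^{r^2}H$. By Lemma \ref{lem:sweep},
\[
\|T^\infty-T\|\le\beta N^{-4/5}\sqrt N\,2^rH\le\zeta\,2^rH .
\]
Symmetrization does not increase $\tn\cdot$, so $h(M_r)\le\beta_0^{r^2}H$. Both $(r-1)^3$ and $p^3+(r-p)^3$ are at most $r^3-r^2$. This gives (C3).

Define $L(f)=\big(f(\partial)e^{\Phi_{2D}}\big)(0)$. By construction and (C1), $L$ has all the asserted properties except possibly positivity.

\medskip\noindent\textbf{Step 4: Positivity.}
For a symmetric tensor $X$ of order $r$, define the Wick polynomial
\[
H_X(w)=\langle X,\partial_t^{\otimes r}\rangle\,e^{\langle t,w\rangle-\|t\|^2/2}\big|_{t=0}.
\]
Its leading term is $\langle X,w^{\otimes r}\rangle$. Every symmetric tensor is a symmetric harmonic tensor plus an element of the sum of the ranges of the $\Pi_{ab}$. The polynomial of the second part has the form $\sum_i\langle v_i,w\rangle^2g_i$ with $\deg g_i\le r-2$. Descending induction on the degree shows that every $f$ of degree at most $D$ can be written as
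\[
f=f_0+\sum_iq_ig_i,\qquad f_0=\sum_{r=0}^DH_{X_r},\qquad\deg g_i\le D-2,
\]
with symmetric harmonic $X_r$. Then $L(f^2)=L(f_0^2)$.

The number $L(H_{X_r}H_{X_{r'}})$ is obtained by applying $\langle X_r,\partial_t^{\otimes r}\rangle\langle X_{r'},\partial_{t'}^{\otimes r'}\rangle$ at the origin to
\[
\exp\Big(\langle t,t'\rangle+\sum_{p=3}^{2D}\langle M_p,(t+t')^{\otimes p}\rangle/p!\Big).
\]
It is therefore a sum over partitions of the $r+r'$ slots. Each block is either a pair joining the two tensors, or a set of size $p\ge3$ contracted with $M_p$.

The partitions into pairs contribute $r!\|X_r\|^2$ if $r=r'$ and nothing otherwise. A partition with a block inside one tensor contributes zero, by (C2). In every other partition all blocks meet both tensors, and some block has size at least three. Its contribution is bounded by $\|X_r\|\|X_{r'}\|$ times the product of $|M_p|_*$ over such blocks. By (C3) this product is at most $\zeta\beta_0^{8D^3}$. There are at most $(2D)^{2D}$ partitions, so
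\[
L(f^2)\ge\Big(1-(D+1)(2D)^{2D}\beta_0^{8D^3}\zeta\Big)\sum_{r=0}^D\|X_r\|^2 .
\]
For $D\le(\log N)^{1/4}$ the subtracted term is $N^{-1/4+o(1)}$. Hence $L(f^2)\ge0$.\hfill$\square$

\end{document}
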